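# Twisted commutative algebras generated in degree two are noetherian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero, every twisted commutative algebra finitely generated in degrees at most two is noetherian. Generators may be even or odd, and one may also tensor with any finitely generated hook-bounded algebra. We deduce noetherianity up to the infinite orthogonal and symplectic groups, and for tuples of infinite matrices up to simultaneous conjugation. This answers two questions of Nagpal, Sam and Snowden.

## 1. Introduction

We work over $\mathbb C$. A *twisted commutative algebra* (tca) is a commutative algebra in the category of polynomial representations of $\mathrm{GL}_\infty$. It is *noetherian* if every submodule of a finitely generated equivariant module is finitely generated. Whether all finitely generated tca's are noetherian is a central open problem in representation stability.

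### Previous results

Write $V$ for the standard representation. Noetherianity is known for:

- tca's finitely generated in degree one (Snowden [Sn1]), and more generally finitely generated tca's whose partitions lie in a fixed hook [NSS1];
- $\mathrm{Sym}(\mathrm{Sym}^2V)$, $\mathrm{Sym}(\Lambda^2V)$, and the coordinate ring of one matrix under $\mathrm{GL}_\infty\times\mathrm{GL}_\infty$ (Nagpal–Sam–Snowden [NSS1]);
- the skew analogues $\Lambda(\mathrm{Sym}^2V)$ and $\Lambda(\Lambda^2V)$ [NSS2];
- $\mathrm{Sym}(V\oplus\mathrm{Sym}^2V)$ and $\mathrm{Sym}(V\oplus\Lambda^2V)$ (Sam–Snowden [SS]).

See [DL, §1.4] for a recent account. None of these results covers two generic bilinear forms.

The ascending chain condition for *radical* ideals is due to Eggermont [Eg] in degree two and to Draisma [Dr] in general. See [ES] for the other classical groups. In positive characteristic noetherianity fails [G2], and in characteristic two it already fails for $\mathrm{Sym}(\Lambda^2V)$ [G1].

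The first open question in [NSS1] asks for noetherianity of $\mathrm{Sym}(P)$ for every finite length $P$ of degree at most two. The fourth asks whether $\mathrm{Sym}(\mathrm{Sym}^2V)$ is noetherian with respect to $\mathrm O_\infty$ or $\mathrm{Sp}_\infty$. We answer both affirmatively.

### New results

Below, *algebra* means a tca in which odd elements are allowed. An algebra is *bounded* if, for some $r,s$, all its partitions satisfy $\lambda_{r+1}\le s$. This is called "essentially bounded" in [NSS1].

**Theorem A.** *Let $D$ be a finitely generated bounded algebra, and let $P$ have finite length and be concentrated in degree two. Then $D\otimes\mathrm{Sym}(P)$ is noetherian. In particular, every algebra finitely generated in degrees at most two is noetherian.*

The second statement follows because an algebra finitely generated in degrees at most one is bounded, by the Cauchy formula.

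For example, for every $m$, each $\mathrm{GL}_\infty\times\mathrm{GL}_\infty$-stable ideal in the coordinate ring of $m$ infinite matrices is generated by finitely many orbits. So is each of its syzygy modules.

Theorem A holds over any field of characteristic zero. Indeed, a strictly ascending chain would be defined over a countable subfield, and such a field embeds in $\mathbb C$.

For $G=\mathrm O_\infty$ or $\mathrm{Sp}_\infty$, let $\mathbf U$ be the standard representation. For $G=\mathrm{GL}_\infty$, let $\mathbf U$ be the sum of the standard representation and its restricted dual. A representation of $G$ is *algebraic* if it is a subquotient of a direct sum of tensor powers of $\mathbf U$.

**Theorem B.** *Let $A$ be a purely even algebra as in Theorem A, and let $G$ be one of these three groups. Every finitely generated algebraic $G$-equivariant $A(\mathbf U)$-module is noetherian. In particular, the ideals in the coordinate ring of $m$ infinite matrices that are stable under simultaneous conjugation satisfy the ascending chain condition.*

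We do not settle the case of unbounded generators of degree three or more.

### Method and credit

Dent and Tange [DT] study $m$ matrices by concatenating them into one matrix and using the bideterminants of that matrix. We similarly concatenate the flattenings of all the tensors in a bounded algebra and its modules at once (Lemma 3). The vanishing of the bideterminants of one rectangular shape makes all these tensors factor, locally, through one finite rank projection. This lets us treat generic forms over an arbitrary bounded base $D$ (§5).

That generality permits an induction on the number of forms. If the forms are not generic, some linear combination of them has bounded rank. We absorb this combination into $D$ and descend along the projective space of combinations (§4).

Theorem B passes from conjugation to the two-sided action, in the spirit of the transmutation used in [DT]. We do not use the basis theorem of [DT].

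The use of finiteness of Tor and of traceless tensors comes from [NSS1]. The dichotomy between generic forms and a combination of bounded rank is that of [Eg]. The use of points on super vector spaces is due to Snowden [Sn2].

## 2. Preliminaries

Vector spaces are super vector spaces, subspaces are graded, and chosen elements are homogeneous for parity. The sign rule is implicit. We write $\Pi$ for the parity shift.

Let $\mathcal P$ be the category of sequences $M=(M[n])_{n\ge0}$ of super representations of the symmetric groups $\mathfrak S_n$. We call $n$ the *degree* and identify $M$ with the functor
$$U\longmapsto M(U)=\bigoplus_n M[n]\otimes_{\mathfrak S_n}U^{\otimes n}.$$
The identity functor is $V$. An element $f\in M[n]$ is a natural multilinear map $(u_1,\dots,u_n)\mapsto f(u_1,\dots,u_n)\in M(U)$. We also index its slots by arbitrary finite sets. The tensor product is pointwise, so
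$$(M\otimes N)[X]=\bigoplus_{X=X_1\sqcup X_2}M[X_1]\otimes N[X_2].$$

Algebras are commutative algebra objects of $\mathcal P$, and their ideals and modules are taken in $\mathcal P$. *Finitely generated* means generated by a finite length subobject. A nonzero algebra is a *domain* if products of nonzero ideals are nonzero. A *point* of an algebra $B$ on $U$ is a homomorphism $B(U)\to\mathbb C$.

Put $\mathbb V=\mathbb C^{\infty|\infty}$, and let $\rho(r,s)$ be the rectangle with $r+1$ rows and $s+1$ columns. We use the following standard facts [BR], [CW, §3.2].

- **(P1)** $\mathcal P$ is semisimple, with simple objects the Schur functors $\mathbf S_\lambda$ and their parity shifts. Subobjects of $M$ correspond to $\mathfrak{gl}(\mathbb V)$-stable subspaces of $M(\mathbb V)$.
- **(P2)** $\mathbf S_\lambda(\mathbb C^{r|s})=0$ if and only if $\lambda\supseteq\rho(r,s)$.

An object is *$(r,s)$-bounded* if none of its partitions contains $\rho(r,s)$. The Littlewood–Richardson rule gives:

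- **(P3)** The partitions in $\mathbf S_\mu\otimes V^{\otimes k}$ are exactly those of size $|\mu|+k$ containing $\mu$. Tensor products of bounded objects are bounded.

In any algebra $B$, the isotypic components with $\lambda\supseteq\rho(r,s)$ therefore form an ideal, which we denote $I_{r,s}(B)$.

**Lemma 1** ([NSS1]). *A finitely generated bounded algebra $D$ is noetherian.*

*Proof.* A finitely generated module $W$ is $(r,s)$-bounded for some $r,s$. By (P2), its submodules are determined by their values on $E=\mathbb C^{r|s}$. The module $W(E)$ is finite over the noetherian ring $D(E)$. ∎

The next lemma is due to Snowden [Sn2] for even algebras. We include a proof that covers the odd case.

**Lemma 2.** *Let $I$ be a nonzero ideal of a finitely generated domain $B$. Then some point of $B$ on a finite-dimensional space $U$ does not kill $I(U)$.*

*Proof.* Suppose otherwise, and take $0\ne f\in I[n]$. By Hilbert's Nullstellensatz every value of $f$ is nilpotent. Let $\mathbb V^1,\dots,\mathbb V^n$ be copies of $\mathbb V$. We show by induction on $j$ that, for fixed $u_i\in\mathbb V^i$, the subspace
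$$f(\mathbb V^1,\dots,\mathbb V^j,u_{j+1},\dots,u_n)\subset B(\mathbb V^1\oplus\dots\oplus\mathbb V^n)$$
is nilpotent. The case $j=0$ has just been noted.

For the inductive step, let $Z=\mathbb V^1\otimes\dots\otimes\mathbb V^{j-1}$, with parity shifted if necessary. Then $f$ defines a $\mathfrak{gl}(\mathbb V^j)$-equivariant algebra homomorphism out of
$$\mathrm{Sym}(Z\otimes\mathbb V^j)=\bigoplus_\lambda\mathbf S_\lambda(Z)\otimes\mathbf S_\lambda(\mathbb V^j).$$
Apply the inductive hypothesis to one even and one odd vector $u_j$. By irreducibility, the kernel contains the summands $(N)$ and $(1^N)$ for some $N$.

The ideal generated by the summand $\mu$ contains every summand $\lambda\supseteq\mu$. Indeed, by (P3), the $\lambda$-isotypic part of a tensor power lies in the span of the permutations of $\mathbf S_\mu\otimes V^{\otimes k}$. Every partition of size greater than $(N-1)^2$ contains $(N)$ or $(1^N)$. This completes the induction.

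Now apply the sum map $\bigoplus_i\mathbb V^i\to\mathbb V$. It shows that $f$ generates a nilpotent ideal, which is impossible in a domain. ∎

Let $B(U)\to O$ be a homomorphism to a supercommutative algebra, and write $U_O=O\otimes U$. A *slot functional* is the $O$-linear extension $U_O\to O$ of a map
$$v\longmapsto f(v,u_2,\dots,u_d),\qquad f\in B[d],\quad u_i\in U.$$
Finitely many slot functionals can be *concatenated* into one even map $\Phi:U_O\to Z_O$. Here $Z$ has one basis vector, of the appropriate parity, for each functional.

For a point $y$, let $\mathrm{Rad}(y)\subset U$ be the common kernel of all slot functionals. Then $y$ factors through $B(U/\mathrm{Rad}(y))$.

**Lemma 3 (concatenation).** *Let $B$ be $(r,s)$-bounded, and put $\rho=\rho(r,s)$ and $E=\mathbb C^{r|s}$.*

1. *Every concatenation $\Phi$ satisfies $\mathbf S_\rho(\Phi)=0$.*
2. *For a point $y$ on a finite-dimensional space, $\mathrm{Rad}(y)$ has codimension at most $r+s$.*
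3. *If a concatenation $\Phi:U_O\to E_O$ is surjective, then every slot functional vanishes on $\ker\Phi$.*

*Proof.* (1) The entries of $\mathbf S_\rho(\Phi)$ are the super analogues of bideterminants of shape $\rho$. Each is a linear combination of values of products $f_1\cdots f_{|\rho|}$ on tensors in $\mathbf S_\rho(U)\otimes U^{\otimes k}$. These values vanish, since $\mathbf S_\rho\otimes V^{\otimes k}$ and $B$ have no partition in common.

(2) By (1), $\mathbf S_\rho(U/\mathrm{Rad}(y))=0$. Now apply (P2).

(3) Let $\sigma$ be a section of $\Phi$, let $v\in\ker\Phi$, and let $\mu$ be a slot functional. Composing the concatenation $(\Phi,\mu)$ with $(\sigma,v)$ gives
$$\begin{pmatrix}1_E&0\\ \mu\sigma&\mu(v)\end{pmatrix}.$$
After a row operation, (1) gives $\mathbf S_\rho(1_E\oplus\mu(v))=0$. Let $\rho^-$ be $\rho$ with its corner box removed. The direct summand of this map that is linear in the last coordinate is $1_{\mathbf S_{\rho^-}(E)}\otimes\mu(v)$. Since $\mathbf S_{\rho^-}(E)\neq0$, we get $\mu(v)=0$. ∎

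## 3. Reduction to a minimal counterexample

Let $R$ be the symmetric algebra on a finite length object, and let $R_0$ be its degree zero part, a noetherian ring. For an $R$-module $M$, put
$$T_i(M)=\mathrm{Tor}_i^R(M,R_0).$$
This is the Koszul homology of $M$ with respect to the generators of positive degree. Call an $R_0$-module $T$ in $\mathcal P$ *finite* if $\bigoplus_nT[n]$ is finitely generated over $R_0$. Following [NSS1], call $M$ **FT** if every $T_i(M)$ is finite.

An FT module is finitely generated, by the graded Nakayama lemma. Summands of FT modules are FT. If two terms of a short exact sequence are FT, so is the third. Hence Theorem A follows from the next statement.

**Theorem 4.** *Let $Q$ have finite length, and let $D$ be a bounded quotient of $\mathrm{Sym}(Q)$. Let $P$ be concentrated in degree two, of finite length $m$. Put $S=\mathrm{Sym}(P)$ and $R=\mathrm{Sym}(Q\oplus P)$. Then every finitely generated $D\otimes S$-module is FT over $R$.*

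**Lemma 5.** *If $W$ is a finitely generated $D$-module and $F$ has finite length, then $W\otimes F\otimes S$ is FT.*

*Proof.* We have $T_i(W\otimes F\otimes S)=\mathrm{Tor}_i^{\mathrm{Sym}(Q)}(W,R_0)\otimes F$. The terms of the Koszul complex of $W$ are finitely generated $D$-modules. By Lemma 1, so is each homology module. These homology modules are killed by the generators of positive degree, so they are finite. ∎

We prove Theorem 4 by induction on $m$, for all $Q$ and $D$ simultaneously. Lemma 5 gives the case $m=0$. Let $m\geq1$, and suppose the theorem fails.

Call an ideal $I\subset D\otimes S$ *good* if every finitely generated module killed by $I$ is FT, and *bad* otherwise. A good ideal is FT, hence finitely generated. So the union of a chain of bad ideals is bad. By Zorn's lemma there is a maximal bad ideal $\mathfrak p$.

The algebra $A=(D\otimes S)/\mathfrak p$ is a domain. To see this, suppose $IJ\subset\mathfrak p$ with $I,J\supsetneq\mathfrak p$. Let $M$ be a finitely generated $A$-module. Then $JM$ and $M/JM$ are finitely generated and are killed by good ideals. So $M$ is FT, contradicting the choice of $\mathfrak p$.

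Replace $D$ by its image in $A$. We now have the following situation:

> **(∗)** $A=(D\otimes S)/\mathfrak p$ is a domain containing $D$, and every finitely generated $A$-module killed by a nonzero ideal of $A$ is FT.

In particular $D$ is a domain. We will show that every finitely generated $A$-module is FT, which is the required contradiction. Section 4 treats $\mathfrak p\neq0$, and Section 5 treats $\mathfrak p=0$.

Fix $(r,s)$ with $r+s$ minimal such that $D$ is $(r,s)$-bounded. Call an element of $P[2]$ *pure* if it is homogeneous for parity and is an eigenvector for $\mathfrak S_2$. Fix a basis $b_1,\dots,b_m$ of $P[2]$ consisting of pure elements. *Orthogonal* will always mean orthogonal for all $m$ forms.

The space $S[X]$ has a basis of monomials $b_\Gamma$. Here $\Gamma$ runs over the perfect matchings of $X$ whose edges are coloured by $1,\dots,m$.

## 4. The case $\mathfrak p\ne0$

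### 4.1. A combination of bounded rank

**Lemma 6.** *There are an integer $c$ and a nonzero ideal $\mathfrak a\subset A$ with the following property. If $x$ is a point of $A$ on a finite-dimensional space $U$, then either $x$ kills $\mathfrak a(U)$, or the bilinear form $x(b(-,-))$ has rank at most $c$ for some nonzero pure $b$.*

*Proof.* Take $0\ne g\in\mathfrak p[n]$ and write
$$g=\sum_\Gamma g_\Gamma b_\Gamma,\qquad g_\Gamma\in D[X_\Gamma].$$
Here $\Gamma$ runs over coloured partial matchings of the $n$ slots, and $X_\Gamma$ is the set of unmatched slots. Among the $\Gamma$ with $g_\Gamma\ne0$, fix one with the most edges. Let $\mathfrak a$ be the ideal generated by $g_\Gamma$. It is nonzero because $D\subset A$. Put $c_0=r+s+m^2n$ and $c=2c_0$.

Suppose all nonzero pure elements have rank greater than $c$ at $x$. Then $b_1,\dots,b_m$ are linearly independent on any subspace $L\subset U$ of codimension at most $c_0$. Otherwise a nonzero pure component of a dependence would vanish on $L\times L$, and so would have rank at most $2c_0$. Thus there are tensors $\omega_1,\dots,\omega_m\in L\otimes L$ dual to the $b_j$, involving at most $2m$ vectors in total.

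Put arbitrary vectors $v_i\in U$ in the slots of $X_\Gamma$. Then fill the edges of $\Gamma$ one at a time. For an edge of colour $j$, use $\omega_j\in L\otimes L$, where $L$ consists of the vectors of $\mathrm{Rad}(x|_D)$ orthogonal to all vectors used so far. At most $mn$ vectors are ever used. So $L$ has codimension at most $c_0$, by Lemma 3(2).

Evaluate $g$ on this tensor and apply $x$. In a nonzero term $\Gamma'$, no slot covered by $\Gamma$ can belong to $X_{\Gamma'}$. By orthogonality, each such slot must be matched with its partner in $\Gamma$. By duality, the colour must be the same. Thus $\Gamma'\supseteq\Gamma$, and maximality gives $\Gamma'=\Gamma$.

Since $g$ vanishes in $A$, we obtain $x(g_\Gamma((v_i)_i))=0$ for all choices of the $v_i$. So $x$ kills $\mathfrak a(U)$. ∎

A nonzero pure element has one of four *types*, given by its parity and its $\mathfrak S_2$-eigenvalue. Fix a type, and let $P_1$ be the corresponding simple object of degree two.

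For each $b_j$ with the given eigenvalue, introduce a variable $t_j$ of degree zero in $\mathcal P$. Choose its parity so that $b_t=\sum t_jb_j$ has the given parity. Let $C$ be the polynomial superalgebra on these variables. The element $b_t$ defines a homomorphism $\mathrm{Sym}(P_1)\to C\otimes A$. Put
$$B=(C\otimes A)\big/\big(I_{c,c}(\mathrm{Sym}(P_1))\big).$$
We grade $B=\bigoplus_{d\ge0}B_d$ by total degree in the $t_j$.

*For some type, there is an even variable $t_i$ no power of which is killed in $B$ by a nonzero ideal of $A$.*

Suppose not. Taking a product of ideals, we get one nonzero ideal $\mathfrak c$ that kills a power of every even variable, for every type. By Lemma 2, some point $x$ kills neither $\mathfrak a$ nor $\mathfrak c$. Lemma 6 gives a nonzero pure element $\sum\tau_jb_j$ of rank at most $c$ at $x$. This form factors through a space of dimension at most $c$, so it kills $I_{c,c}(\mathrm{Sym}(P_1))$, by (P2). Hence $t_j\mapsto\tau_j$ extends $x$ to a point of the algebra $B$ of that type. Some even variable is nonzero at this point, so $x$ kills $\mathfrak c$. This is a contradiction.

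Fix such a type, and number the even variables $t_1,\dots,t_h$.

### 4.2. Applying the inductive hypothesis

**Lemma 7.** *Let $N$ be a finitely generated graded $B$-module. Suppose $(t_1,\dots,t_h):N_d\to N_{d+1}^{\oplus h}$ is injective for all $d$. Then $N_d$ is FT over $R$ for all large $d$.*

*Proof.* Fix $k\le h$. Put $C_k=C[1/t_k]_0$, the polynomial superalgebra on the $t_j/t_k$ with $j\ne k$. In $C_k\otimes R$, replace the generator $b_k$ by $b_t/t_k$. This exhibits $B[1/t_k]_0$ as a quotient of $D'\otimes\mathrm{Sym}(P')$, where $P'$ has length $m-1$ and
$$D'=C_k\otimes D\otimes\big(\mathrm{Sym}(P_1)/I_{c,c}\big)$$
is bounded. By induction on $m$, the module $N[1/t_k]_0$ is FT over $C_k\otimes R$.

Let $R_{00}\subset R_0$ be the polynomial ring on the even generators, and let $\mathbb P=\mathrm{Proj}\,R_{00}[t_1,\dots,t_h]$. Each $N[n]$ defines a coherent sheaf on $\mathbb P$. Together these form a sheaf $\mathcal N$ of $R$-modules. Let $\mathcal T_i$ be its Koszul homology sheaves. The preceding paragraph shows that, for each $i$, we have $\mathcal T_i[n]=0$ for large $n$.

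The Čech–Koszul double complex of $\mathcal N(d)$ is bounded in each degree $n$. Write $\mathbb H^*$ for its total cohomology. There are two spectral sequences
$$H^j(\mathbb P,\mathcal T_i(d))\ \Longrightarrow\ \mathbb H^{j-i}\ \Longleftarrow\ T_i\big(H^j(\mathbb P,\mathcal N(d))\big),\qquad 0\le j<h.$$
The first shows that each $\mathbb H^q$ is finite.

By Serre vanishing, for large $d$ we have $H^j(\mathcal T_i(d))=0$ whenever $j>0$ and $i<h$. Then $\mathbb H^q=0$ for $q>0$. Also, $\mathbb H^0$ is a subquotient of $H^0(\mathcal T_0(d))$. So it lies in degrees at most some $n_0$ independent of $d$.

Suppose $j>0$ is maximal with $H^j(\mathcal N(d))\ne0$. The second spectral sequence gives $\mathbb H^j=T_0(H^j(\mathcal N(d)))$. This is nonzero by Nakayama's lemma, a contradiction. Hence the higher cohomology of $\mathcal N(d)$ vanishes, and
$$T_i\big(H^0(\mathcal N(d))\big)=\mathbb H^{-i}.$$
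So $H^0(\mathcal N(d))$ is FT and is generated in degrees at most $n_0$.

The map $N_d\to H^0(\mathcal N(d))$ is injective by hypothesis. For large $d$ it is bijective in the finitely many degrees $n\le n_0$, by Serre's theorem. It is therefore an isomorphism. ∎

### 4.3. Descent

Call an $A$-module *torsion* if it is a sum of submodules each killed by a nonzero ideal. These ideals may be taken finitely generated. Since $A$ is a domain, the torsion modules form a Serre subcategory closed under direct sums. Finitely generated torsion modules are FT, by (∗).

Let $\mathcal G$ be the quotient category. We need three observations.

**(a)** $A$ and $\Pi A$ are simple in $\mathcal G$. They are torsion-free, and their proper quotients are torsion.

**(b)** For any $M$, the functor $-\otimes_AM$ induces an additive functor on $\mathcal G$. This holds because $\mathrm{Tor}_i^A(T,M)$ is torsion whenever $T$ is.

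**(c)** If two finitely generated torsion-free modules are isomorphic in $\mathcal G$ and one is FT, then so is the other. Indeed, they contain isomorphic submodules with torsion quotients, and these quotients are FT.

Let $B'$ be the image of
$$B\longrightarrow\prod_{k=1}^h B[1/t_k]/\text{torsion}.$$
Each $B'_d$ is torsion-free, and it is nonzero by our choice of type. It is a quotient of a finite sum of copies of $A$ and $\Pi A$. By (a), it is isomorphic in $\mathcal G$ to a nonempty finite sum of such copies. The map
$$(t_1,\dots,t_h):B'_d\longrightarrow (B'_{d+1})^{\oplus h}$$
is injective. By semisimplicity it is *split* injective in $\mathcal G$.

Let $M$ be a finitely generated torsion-free $A$-module, and put $N=(B'\otimes_AM)/\text{torsion}$. By (b), the map $N_d\to N_{d+1}^{\oplus h}$ is split injective in $\mathcal G$. Its kernel is therefore torsion, hence zero. By Lemma 7, $N_d$ is FT for large $d$.

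By (b) again, $N_d$ is isomorphic in $\mathcal G$ to a nonempty finite sum of copies of $M$ and $\Pi M$. By (c), this sum is FT. So $M$ is FT.

Finally, let $M$ be any finitely generated $A$-module, with torsion submodule $M_{\rm tors}$. We have shown that $M/M_{\rm tors}$ is FT. The exact sequence
$$T_1(M/M_{\rm tors})\to T_0(M_{\rm tors})\to T_0(M)$$
shows that $M_{\rm tors}$ is finitely generated, hence FT. Thus $M$ is FT. This finishes the case $\mathfrak p\ne0$.

## 5. The case $\mathfrak p=0$

Now $A=D\otimes S$. Put $E=\mathbb C^{r|s}$.

### 5.1. A sufficiently generic point

**Lemma 8.** *There is a point $y$ of $D$ on $E$ with $\mathrm{Rad}(y)=0$.*

*Proof.* Put $I=I_{r-1,s}(D)\,I_{r,s-1}(D)$, omitting any factor with a negative index. Minimality of $r+s$ shows that each factor is nonzero. Since $D$ is a domain, $I$ is not nilpotent. Since $D$ is $(r,s)$-bounded, $I(E)$ is not nilpotent either. So some point $y$ does not kill $I(E)$. A point with nonzero radical factors through $\mathbb C^{r-1|s}$ or $\mathbb C^{r|s-1}$, and hence kills $I(E)$. ∎

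Choose a basis $u_1,u_2,\dots$ of $\mathbb V$ whose first $r+s$ vectors span $E$. Let $\mathbb V_k$ be the span of the first $k$ vectors, and let $\bar\pi:\mathbb V\to E$ be the coordinate projection.

Choose distinct integers $\iota(i,j)>\max(i,r+s)$, for $i\ge1$ and $1\le j\le m$, such that $b_j(u_i,u_{\iota(i,j)})$ is even. Define a point $x$ of $A$ on $\mathbb V$ as follows. On $D(\mathbb V)$ it is $y\circ D(\bar\pi)$. On $S(\mathbb V)$ it sends the free generators $b_j(u_i,u_{\iota(i,j)})$ to $1$, and all other $b_j(u_i,u_k)$ with $i\le k$ to $0$.

The last nonzero coordinate of the functional $x(b_j(u_i,-))$ is at position $\iota(i,j)$. Hence:

> **(∗∗)** These functionals, together with the coordinates of $\bar\pi$, are linearly independent.

Let $O$ be the localization of $A(\mathbb V)$ at the even elements not killed by $x$. It is a local ring with residue field $\mathbb C$. For an $A$-module $M$ and a $D$-module $W$, put
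$$M_x=O\otimes_{A(\mathbb V)}M(\mathbb V),\qquad W_O=(W\otimes S)_x.$$
Both functors are exact. Each $g\in M[p]$ extends to an $O$-linear map $\mathbb V_O^{\otimes p}\to M_x$. From now on the forms $b_j$ take values in $O$, and orthogonality refers to these values.

By Lemma 8, there are slot functionals of $D$, with fixed arguments in $E$, whose values at $y$ form a basis of $E^*$. Concatenate them into $\Phi:\mathbb V_O\to E_O$. The restriction of $\Phi$ to $E_O$ is invertible, since it is invertible at $x$. So
$$\pi=(\Phi|_{E_O})^{-1}\Phi$$
is a projection of $\mathbb V_O$ onto $E_O$. It reduces to $\bar\pi$ at $x$.

**Lemma 9.**

1. *Let $W$ be an $(r,s)$-bounded $D$-module and let $w\in W[d]$. Then $w(v_1,\dots,v_d)=w(\pi v_1,\dots,\pi v_d)$ in $W_O$, for all $v_i\in\mathbb V_O$.*
2. *For every $k$ and every $e\in E$, there is $v\in\mathbb V_O$ orthogonal to $\mathbb V_k$ with $\pi v=e$.*
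3. *Let $L_k$ consist of the elements of $\ker\pi$ orthogonal to $\mathbb V_k$. There are $\omega_1,\dots,\omega_m\in L_k\otimes_OL_k$ dual to $b_1,\dots,b_m$.*

*Proof.* (1) Apply Lemma 3(3) to the square-zero extension $D\oplus W$, with coefficients in $O\oplus W_O$. It shows that $w$ vanishes when its first argument lies in $\ker\pi$. Permuting the slots gives the same for every argument.

(2) Consider the map from $\mathbb V_O$ to a finite free module given by
$$v\longmapsto\big(\pi v,\ (b_j(u_i,v))_{i\le k,\ j\le m}\big).$$
It is surjective by (∗∗) and Nakayama's lemma. This proves (2).

(3) The kernel $L_k$ of this map is a direct summand of $\mathbb V_O$. Its reduction $\bar L$ at $x$ has finite codimension in $\mathbb V$. Suppose a nonzero combination $b$ of the $b_j$ vanishes on $\bar L\times\bar L$ at $x$. By (∗∗), the map $u\mapsto x(b(u,-))$ then embeds $\bar L$ in the finite-dimensional space $(\mathbb V/\bar L)^*$, which is impossible. By Nakayama's lemma, the map $(b_1,\dots,b_m)$ on $L_k\otimes_OL_k$ is surjective. ∎

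### 5.2. Contractions

For a $D$-module $W$, define $\Sigma W$ by $(\Sigma W)[X]=W[X\sqcup\{*\}]$. This is an exact functor on $D$-modules. It preserves $(r,s)$-boundedness, by the branching rule. It preserves finite generation, because
$$\Sigma(\mathrm{Sym}(Q)\otimes F)=\mathrm{Sym}(Q)\otimes(\Sigma Q\otimes F\oplus\Sigma F).$$

For $f\in D[d]$ there is a $D$-linear map, possibly odd,
$$c_f:W\otimes V\to\Sigma^{d-1}W,\qquad w\otimes v\longmapsto w\,f(v,*_2,\dots,*_d).$$

Fix a partition $\nu$ of $n$. Write $\mathbf S_\nu=\varepsilon V^{\otimes n}$, where $\varepsilon\in\mathbb C\mathfrak S_n$ is a primitive idempotent. For an $(r,s)$-bounded $D$-module $W$, put
$$M(W)=W\otimes\mathbf S_\nu\otimes S.$$
Consider the following finitely many $A$-linear maps on $M(W)$:

- apply some $b_j$ to two of the $n$ tensor factors, landing in $W\otimes V^{\otimes(n-2)}\otimes S$;
- apply $c_f$ to one tensor factor, where $f\in D[d]$ is one of the elements used in $\Phi$, landing in $\Sigma^{d-1}W\otimes V^{\otimes(n-1)}\otimes S$.

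Let $K(W)$ be their common kernel.

Call $t\in\mathbb V_O^{\otimes n}$ *traceless* if it is killed by $\pi$ in each single factor and by each $b_j$ in each pair of factors. The traceless tensors form an $\mathfrak S_n$-stable $O$-module $\mathcal H$.

**Lemma 10.** *Every element of $K(W)_x$ is a sum of elements $w\otimes\varepsilon t$ with $w\in W_O$ and $t\in\mathcal H$.*

*Proof.* Let $z\in K(W)_x\subset W_O\otimes_O\mathbb V_O^{\otimes n}$. It is killed by each $b_j$ in each pair of factors. Substituting the fixed arguments of $\Phi$ for the symbols $*_i$ shows that $z$ is killed by $\Phi$, and hence by $\pi$, in each factor.

Choose $k$ with $z\in W_O\otimes_O(\mathbb V_k)_O^{\otimes n}$. We construct an $O$-linear map $\Psi:(\mathbb V_k)_O^{\otimes n}\to\mathcal H$. First apply $(1-\pi)^{\otimes n}$. Then, for each pair of factors in turn, apply the operator
$$1-\sum_{j=1}^m\omega_j\circ b_j$$
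in that pair. At each step, choose $k'$ such that the image obtained so far lies in $(\mathbb V_{k'})_O^{\otimes n}$, and take the $\omega_j$ from Lemma 9(3) for this $k'$.

Each step makes the contractions in the current pair vanish. It preserves the vanishing of $\pi$, since $L_{k'}\subset\ker\pi$. It also preserves the vanishing of contractions in earlier pairs. For a disjoint pair, the operations commute. For a pair sharing one factor, this follows from orthogonality.

Thus $\Psi$ takes values in $\mathcal H$. Each of these operators fixes $z$, and so does $\varepsilon$. Hence $z=(1\otimes\varepsilon\Psi)z$. ∎

**Proposition 11.** *For every nonzero $A$-submodule $N\subset M(W)$, there is a nonzero $D$-submodule $W_1\subset W$ with $K(W_1)_x\subset N_x$.*

*Proof.* Take $0\ne g\in N[p]$ and write
$$g=\sum_{\Gamma,Y}g_{\Gamma,Y}\,b_\Gamma,\qquad g_{\Gamma,Y}\in W[X]\otimes\mathbf S_\nu[Y].$$
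In each term the $p$ slots are partitioned into a set $X$, a set $Y$ of size $n$, and the slots covered by the coloured matching $\Gamma$. Fix a nonzero term for which $\Gamma$ has the most edges.

Let $t\in\mathcal H$, and let $e_i\in E$ for $i\in X$. Fill the slots of $g$ in the following order.

1. Put $t$ in the slots $Y$, and choose $k$ with $t\in(\mathbb V_k)_O^{\otimes n}$.
2. In each slot $i\in X$, put a vector $v_i$ orthogonal to $\mathbb V_k$ with $\pi v_i=e_i$.
3. Fill the edges of $\Gamma$ one at a time. For an edge of colour $j$, use $\omega_j\in L_{k'}\otimes L_{k'}$, where $\mathbb V_{k'}$ contains every basis vector involved so far.

The resulting value lies in $N_x$. Consider a term $(\Gamma',Y')$ that contributes to it, with remaining set $X'$.

By Lemma 9(1), $X'$ contains no slot of $Y$ and no slot covered by $\Gamma$. No slot of $Y$ is covered by $\Gamma'$: tracelessness excludes an edge inside $Y$, and orthogonality excludes an edge leaving $Y$. Hence $Y'=Y$.

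The slots covered by $\Gamma$ must therefore be covered by $\Gamma'$. Orthogonality and duality give $\Gamma'\supseteq\Gamma$, and maximality gives equality. Using Lemma 9(1) once more, we obtain
$$g_{\Gamma,Y}(e\otimes t)\in N_x\qquad\text{for all }e\in E^{\otimes X},\ t\in\mathcal H.$$

The elements of $W[X]\otimes\mathbf S_\nu[Y]$ with this property form a nonzero $\mathfrak S_X\times\mathfrak S_Y$-submodule. Since $\mathbf S_\nu[Y]$ is irreducible, this submodule is $Z\otimes\mathbf S_\nu[Y]$ for a nonzero $\mathfrak S_X$-submodule $Z\subset W[X]$. In particular,
$$w(e)\otimes\varepsilon t\in N_x\qquad\text{for all }w\in Z,\ e\in E^{\otimes X},\ t\in\mathcal H.$$

Let $W_1$ be the $D$-submodule generated by $Z$. By Lemma 9(1), the elements $w(e)$ generate $(W_1)_O$ over $O$. Lemma 10, applied to $W_1$, finishes the proof. ∎

The next argument is that of [NSS1, §2.2].

**Lemma 12.** *A finitely generated $A$-module $M$ with $M_x=0$ is killed by a nonzero ideal.*

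*Proof.* Let $g\in M[p]$ be one of finitely many generators. Let $z$ be its value on $p$ distinct even basis vectors. There is an even $\alpha\in A(\mathbb V)$ with $x(\alpha)\ne0$ and $\alpha z=0$.

If $\alpha^kz'=0$ and $\xi\in\mathfrak{gl}(\mathbb V)$, the Leibniz rule gives $\alpha^{k+1}\xi z'=0$. Any value of $g$ on basis vectors is obtained from $z$, up to sign, by applying $2p$ matrix units: first move the arguments to unused basis vectors, then move them to their targets. So $\alpha^{2p+1}$ kills all values of $g$.

The product of these powers over all generators kills $M(\mathbb V)$ and is nonzero at $x$. Thus the annihilator of $M(\mathbb V)$ is nonzero. It is $\mathfrak{gl}(\mathbb V)$-stable, so by (P1) it comes from an ideal of $A$. ∎

### 5.3. End of the proof

Call a module *hereditarily FT* if all its submodules are FT. This property passes to submodules, quotients and extensions. By (∗), it holds for every finitely generated module killed by a nonzero ideal, since all quotients of such a module are FT.

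**Claim.** *For every $n$ and every finitely generated $(r,s)$-bounded $D$-module $W$, the module $W\otimes V^{\otimes n}\otimes S$ is hereditarily FT.*

We use induction on $n$. It suffices to treat $M(W)$ for each partition $\nu$ of $n$.

For every such $W$, the quotient $M(W)/K(W)$ embeds in the sum of the targets of the contractions. It is therefore hereditarily FT, by induction on $n$. (For $n=0$ it is zero.) Since $M(W)$ is FT by Lemma 5, the module $K(W)$ is FT. In particular it is finitely generated.

By Lemma 1, $W$ is noetherian. By noetherian induction we may assume that $M(W/W_1)$ is hereditarily FT for every nonzero submodule $W_1\subset W$.

Let $N\subset M(W)$ be nonzero, and choose $W_1$ as in Proposition 11. The module $M(W)/K(W_1)$ is an extension of $M(W/W_1)$ by $M(W_1)/K(W_1)$, so it is hereditarily FT. Its quotient
$$M(W)/(K(W_1)+N)$$
is therefore FT.

The module $(K(W_1)+N)/N$ is finitely generated, and its localization at $x$ is zero. By Lemma 12 and (∗), it is FT. Hence $M(W)/N$ is FT, and so is $N$. This proves the claim.

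Take $W=D$. Every finitely generated $A$-module is a quotient of a finite sum of modules $A\otimes V^{\otimes n}$ and their parity shifts. So every finitely generated $A$-module is FT. This finishes the case $\mathfrak p=0$, and proves Theorem 4 and Theorem A. ∎

## 6. Proof of Theorem B

A module as in Theorem B is a subquotient of $M(\mathbf U)$ for some finitely generated free $A$-module $M$. It suffices to prove the ascending chain condition for $G$-stable submodules of $M(\mathbf U)$.

We enlarge the group and add one generic form.

- For $G=\mathrm O_\infty$ or $\mathrm{Sp}_\infty$, put $\widetilde G=\mathrm{GL}_\infty$. Let $J$ be $\mathrm{Sym}(\mathrm{Sym}^2\mathbf U)$ or $\mathrm{Sym}(\Lambda^2\mathbf U)$, respectively.
- For $G=\mathrm{GL}_\infty$, put $\widetilde G=\mathrm{GL}_\infty\times\mathrm{GL}_\infty$, acting on $\mathbf U=\mathbb C^\infty\oplus\mathbb C^\infty$. Embed $G$ by $g\mapsto(g,(g^{\mathsf T})^{-1})$. Let $J=\mathrm{Sym}(\mathbb C^\infty\otimes\mathbb C^\infty)$.

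In each case $G$ is the stabilizer of the standard form or pairing $\beta\in\mathrm{Spec}\,J$.

By Theorem A, the $\widetilde G$-stable submodules of the $A(\mathbf U)\otimes J$-module $M(\mathbf U)\otimes J$ satisfy the ascending chain condition. In the last case we restrict to the diagonal subgroup of $\widetilde G$, and use that $D(V\oplus V)$ is bounded by the Littlewood–Richardson rule.

Let $\sigma:M(\mathbf U)\otimes J\to M(\mathbf U)$ be evaluation at $\beta$. For a $G$-stable submodule $N$, put
$$\widetilde N=\{f\in M(\mathbf U)\otimes J:\ \sigma(\gamma f)\in N\text{ for all }\gamma\in\widetilde G\}.$$
This is a $\widetilde G$-stable submodule, and $N\mapsto\widetilde N$ preserves inclusions. It remains to show that $\sigma(\widetilde N)=N$.

Write $U_n$, $G_n$, $\widetilde G_n$ and $J_n$ for the standard finite-dimensional truncations. Let $z\in N\cap M(U_n)$, and let $Z\subset N$ be its finite-dimensional $G_n$-span.

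The nondegenerate forms or pairings make up the orbit $\widetilde G_n/G_n$. This orbit is the principal open subset of $\mathrm{Spec}\,J_n$ defined by the determinant. On it, $Z$ defines a homogeneous vector bundle with fibre $\gamma Z$ at $\gamma\beta$. Since the orbit is affine, this bundle has a section taking the value $z$ at $\beta$. Clearing denominators and rescaling gives $f\in M(U_n)\otimes J_n$ with
$$\sigma(f)=z,\qquad \sigma(\gamma f)\in Z\quad\text{for all }\gamma\in\widetilde G_n.$$

Now let $n'\ge n$. For $\gamma$ in a dense open subset of $\widetilde G_{n'}$, the restriction of $\beta$ to $\gamma U_n$ is nondegenerate. There is then $g\in G_{n'}$ with $g\gamma U_n=U_n$. This follows from Witt's theorem, or from a choice of dual bases in the last case. The restriction of $g\gamma$ to $U_n$ is an element $\gamma'\in\widetilde G_n$, and
$$\sigma(\gamma f)=g^{-1}\sigma(\gamma'f)\in N.$$
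By density, $\sigma(\gamma f)\in N$ for every $\gamma\in\widetilde G_{n'}$. Thus $f\in\widetilde N$, and $z\in\sigma(\widetilde N)$. ∎
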